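# Scattering and blow-up for axisymmetric solutions of the modified Zakharov–Kuznetsov equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study large axisymmetric solutions of the cubic Zakharov–Kuznetsov equation. In $\mathbb R^3$, every such $H^1$ solution of the defocusing equation scatters. For the focusing equation we prove the sharp dichotomy below the ground state: solutions either scatter or blow up in finite or infinite time. In the energy-critical case $\mathbb R^4$ we prove finite-time blow-up, in particular for all axisymmetric $H^s$ data, $s>3$, of negative energy. The proofs use a transverse virial identity for the equation.

## 1. Introduction

Consider real solutions of the modified Zakharov–Kuznetsov (ZK) equation
$$u_t+\partial_x(\Delta u+\mu u^3)=0,\qquad u(0)=u_0,\qquad (x,y)\in\mathbb R\times\mathbb R^n, \tag{1}$$
with $\mu=1$ (focusing) or $\mu=-1$ (defocusing). The mass and energy
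$$M(u)=\int u^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac\mu4\int u^4$$
are conserved. Write $\|\cdot\|$ for the $L^2$ norm and $S(t)=e^{-t\partial_x\Delta}$. A global solution *scatters* if $S(-t)u(t)$ converges in $H^1$ as $t\to\pm\infty$. A function is *axisymmetric* if it depends only on $x$ and $r=|y|$. The flow preserves this class, which is the analogue of the radial class for isotropic equations.

For nonlinear Schrödinger equations, the ground state separates scattering from blow-up. This was first proved for radial data by Kenig–Merle [KM] and Holmer–Roudenko [HR]. We treat the corresponding problem for (1).

### Previously known results

*Well-posedness.* Grünrock [G] proved local well-posedness of (1) in $H^s(\mathbb R^3)$ for $s>1/2$. Kinoshita [Ki] proved global well-posedness for small data in the critical Sobolev space in dimensions three and higher. For higher powers in the plane, Farah, Linares and Pastor [FLP] proved global existence below the ground state, with scattering for small data.

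*Scattering.* Results for ZK equations concern small data [FLP, CoK] or the final-state problem [FS]. For large solutions of the quadratic equation, local decay along sequences of times is known [MMPP]. Large-data scattering is known for one-dimensional *defocusing* equations of KdV type [D, FLPV, CLS]. It rests on Tao's monotonicity formula [T], which uses both the dimension and the sign.

*Blow-up.* The known theorems are perturbative around solitons, at or near the mass-critical power. See [MM, La] for generalized KdV and [FHRY, CLY, BGMY] for the planar cubic ZK equation. In three dimensions there are numerical studies [Nu].

To my knowledge, no scattering theorem for general large data, with or without symmetry, was known for any ZK equation. I also know of no blow-up theorem for one on $\mathbb R^d$ with $d\ge3$.

### New results

Let $Q\in H^1(\mathbb R^3)$ be the positive radial solution of $\Delta Q-Q+Q^3=0$.

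**Theorem 1.** *Let $u_0\in H^1(\mathbb R^3)$ be axisymmetric. Suppose that either*

- *(a) $\mu=-1$; or*
- *(b) $\mu=1$, $M(u_0)E(u_0)<M(Q)E(Q)$ and $\|u_0\|\|\nabla u_0\|<\|Q\|\|\nabla Q\|$.*

*Then the solution of (1) is global and scatters.*

**Theorem 2.** *Let $\mu=1$, and let $u_0\in H^1(\mathbb R^3)$ be axisymmetric with*
$$M(u_0)E(u_0)<M(Q)E(Q),\qquad \|u_0\|\|\nabla u_0\|>\|Q\|\|\nabla Q\|.$$
*Then either $u$ blows up in finite positive time, or there is $c>0$ such that*
$$\sup_{0\le t\le T}\|\nabla_yu(t)\|\ge cT^{1/4}\qquad\text{for all }T>0.$$
*The same holds for negative times.*

The threshold is sharp, since the soliton $Q(x-t,y)$ lies on it. The datum $aQ$ falls under Theorem 1 if $0<a<1$ and under Theorem 2 if $a>1$.

In $\mathbb R^4$, let $W=(1+(x^2+r^2)/8)^{-1}$, so that $\Delta W+W^3=0$. For $s>3$, the classical energy method [Ka1] gives a unique maximal solution in $C_tH^s(\mathbb R^4)$.

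**Theorem 3.** *Let $\mu=1$ and $s>3$. Let $u_0\in H^s(\mathbb R^4)$ be axisymmetric, with $E(u_0)<E(W)$ and $\|\nabla u_0\|>\|\nabla W\|$. Then the solution blows up in finite time in both time directions.*

Negative energy implies the threshold inequalities in Theorems 2 and 3. No weighted or zero-mean condition is imposed. We do not settle the problem without symmetry, and we do not decide whether the infinite-time alternative in Theorem 2 occurs.

### Method

Our decay argument resembles Faminskii's proof of decay in a strip [F], which builds on Kato's identity [Ka2] and work of Larkin and Tronco. There, differentiating $\int\psi(x)u^2$ produces the internal dissipation $\int\psi'(3u_x^2+u_y^2)$. A weighted Ladyzhenskaya inequality absorbs the nonlinear flux. The *transverse* part of the dissipation then forces decay, because the walls confine the solution.

Here axisymmetry plays a role similar to that of the walls. A weight in $x$ cannot follow a solution drifting along the axis. However, formally
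$$\int\psi u^2=-\langle(\psi\partial_x+\psi')u,\partial_x^{-1}u\rangle,$$
and our functional has a similar form, with a transverse vector field in place of $\psi\partial_x$. This functional is invariant under translations in $x$ and produces only transverse dissipation. This dissipation dominates the nonlinearity exactly up to the ground state. Local smoothing recovers the derivative in the nonlinearity.

The main difficulty is that $\partial_x^{-1}$ is unbounded. In $\mathbb R^3$ we truncate it. In $\mathbb R^4$ we control a weighted antiderivative through an auxiliary planar ZK equation.

Several ideas are borrowed. Transverse virial identities were used for KP equations by Turitsyn–Falkovich and Saut [S], and for Schrödinger equations by Martel [Ma]. The localization follows Ogawa–Tsutsumi [OT]; for the Riccati argument of Section 7, compare [Z, §1.1]. The passage from averaged decay to scattering follows the strategy of Dodson–Murphy [DM].

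**Notation.** Put
$$A(g)=\|g_x\|^2,\qquad B(g)=\|\nabla_yg\|^2,\qquad U(g)=\int g^4.$$
We omit the argument when it is clear. The variables dual to $(x,y)$ are $(\xi,\eta)$, and $\Pi_\varepsilon$ is the Fourier projection onto $|\xi|\le\varepsilon$. By the symmetry $u\mapsto u(-t,-x,y)$, it suffices to treat positive times.

## 2. Weighted identities

Let $\phi=\phi(y)$ be smooth, with bounded derivatives of every positive order. Define
$$\Lambda=\nabla\phi\cdot\nabla_y+\tfrac12\Delta\phi,\qquad
\mathcal D(h)=\int\nabla^2\phi(\nabla_yh,\nabla_yh)-\frac14\int(\Delta^2\phi)\,h^2.$$
The operator $\Lambda$ is skew-symmetric and commutes with Fourier multipliers in $x$. Integration by parts gives
$$\langle\Lambda g,g^3\rangle=\frac14\int(\Delta\phi)\,g^4,\qquad g\in H^1\cap L^6. \tag{2}$$

**Lemma 4.** *Suppose that $v,f\in C_tL^2$, $h=v_x\in C_tH^1$ and $v_t+\Delta h+f=0$. Then $I=\frac12\langle\Lambda h,v\rangle$ satisfies*
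$$I'=\mathcal D(h)-\langle\Lambda h,f\rangle. \tag{3}$$
*If $\phi$ is bounded, then also*
$$\frac d{dt}\int\phi v^2=4I-2\int\phi vf. \tag{4}$$

*Proof.* By mollifying in space and passing to the limit in the time-integrated identities, we may assume $v\in C^1_tH^\infty$.

Since $\Lambda\partial_x$ is symmetric, $I'=\langle\Lambda h,v_t\rangle$. We have $\langle\Lambda h,h_{xx}\rangle=-\langle\Lambda h_x,h_x\rangle=0$. Integration by parts gives $-\langle\Lambda h,\Delta_yh\rangle=\mathcal D(h)$. This proves (3).

Total $x$-derivatives integrate to zero, so
$$-2\int\phi v\Delta v_x=2\int v\,\nabla\phi\cdot\nabla_yh=2\langle\Lambda h,v\rangle.$$
This proves (4). ∎

For $R\ge1$ put $\theta=\min(r/R,1)$. We use the weights
$$\phi_1=R^2\sqrt{1+r^2/R^2},\qquad \phi_2=R^2\big(1-e^{-r^2/(2R^2)}\big).$$
Both satisfy
$$|\nabla\phi|\lesssim R\theta,\qquad|\Delta\phi-n|\lesssim\theta^2,\qquad|\Delta^2\phi|\lesssim R^{-2}. \tag{5}$$
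Moreover $\phi_2''=(1-r^2/R^2)e^{-r^2/(2R^2)}\le1-\theta^2$. Hence, for $\phi=\phi_2$ and axisymmetric $h$,
$$\mathcal D(h)\le\int(1-\theta^2)h_r^2+CR^{-2}\|h\|^2. \tag{6}$$

**Lemma 5 (weighted Ladyzhenskaya inequality).** *For axisymmetric $g\in H^1(\mathbb R^{1+n})$,*
$$\int\theta^2g^4\lesssim
\begin{cases}R^{-1}\|g\|^2\|g_x\|\|\theta g_r\|,&n=2,\\ R^{-2}\|g\|^2\|g_x\|\|g_r\|,&n=3.\end{cases}$$

*Proof.* By density take $g\in C_c^\infty$. Since $\theta$ is nondecreasing, for fixed $x$,
$$\sup_r\theta^2g^2\le2\int_0^\infty\theta^2|gg_r|\,dr.$$
Because $\theta\le r/R$, the right side is at most $CR^{-1}\|g\|_{L^2_y}\|\theta g_r\|_{L^2_y}$ if $n=2$. It is at most $CR^{-2}\|g\|_{L^2_y}\|g_r\|_{L^2_y}$ if $n=3$. Multiply by $\|g\|_{L^2_y}^2$, integrate in $x$, and use
$$\sup_x\|g\|_{L^2_y}^2\le\|g\|\|g_x\|. \tag{7}$$
This proves both bounds. ∎

Now let $u\in C_tH^1(\mathbb R^3)$ solve (1), so that $u^3\in C_tL^2$. Apply Lemma 4 with
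$$h=(1-\Pi_\varepsilon)u,\qquad v=\partial_x^{-1}h,\qquad f=\mu(1-\Pi_\varepsilon)(u^3).$$
The resulting functional $I_\varepsilon$ satisfies
$$I_\varepsilon'=\mathcal D(h)-\mu\langle\Lambda h,u^3\rangle,\qquad |I_\varepsilon|\le\varepsilon^{-1}\|\Lambda u\|\|u\|. \tag{8}$$

## 3. The threshold in three dimensions

Let $m=M(Q)$. The Pohozaev identities give $\|\nabla Q\|^2=3m$, $U(Q)=4m$ and $E(Q)=m/2$. Weinstein's sharp inequality [W] is
$$U(g)\le\frac4{3\sqrt3\,m}\|g\|\|\nabla g\|^3.$$
Apply it to $g(\lambda x,y)$ with $\lambda^2=B(g)/(2A(g))$. This gives
$$U(g)\le2\kappa(g)B(g),\qquad\text{where }\ \kappa(g)=\frac{\|g\|\|g_x\|}{m}. \tag{9}$$

**Lemma 6.** *Let $\mu=1$ and $\mathcal E:=M(u_0)E(u_0)/(M(Q)E(Q))<1$. Throughout the lifespan the following hold.*

1. *In the case of Theorem 1(b), $\kappa(u)^2\le\mathcal E$, and $u$ is bounded in $H^1$.*
2. *In the case of Theorem 2, $A>m^2/M$ and $B-\frac12U\le-\delta A$, where $\delta=1-\max(\mathcal E,0)$.*

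*Proof.* Put $b=MB/m^2$. By (9),
$$\mathcal E=2ME/m^2\ge\kappa^2+(1-\kappa)b. \tag{10}$$
Subtracting $1$ gives $(1-\kappa)(b-1-\kappa)<0$. Thus $\kappa\ne1$. If $\kappa<1$, then $b<1+\kappa$ and $\kappa^2+b<3$. If $\kappa>1$, both inequalities are reversed.

Now
$$\kappa^2+b=3\,\frac{\|u\|^2\|\nabla u\|^2}{\|Q\|^2\|\nabla Q\|^2}.$$
By continuity, $\kappa<1$ at all times in case 1, and $\kappa>1$ at all times in case 2.

In case 1, (10) gives $\kappa^2\le\mathcal E$ and then bounds $b$. In case 2, $A>m^2/M$, so $2E=\mathcal Em^2/M\le(1-\delta)A$. Finally, $B-\frac12U=2E-A$. ∎

## 4. Decay of the potential energy

**Proposition 7.** *Under the hypotheses of Theorem 1, $u$ is global and*
$$\int_0^TU(u(t))\,dt\lesssim T^{7/8},\qquad T\ge1.$$

*Proof.* The solution is bounded in $H^1$, by conservation or by Lemma 6. It is therefore global by the local theory ([G], or Section 5). Constants below may depend on $u_0$.

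Use (8) with $\phi=\phi_1$ and $\varepsilon=R^{-6}$. Then $|I_\varepsilon|\lesssim R^7$.

Rescaling $x$ in Sobolev's inequality gives $\|g\|_6\lesssim A(g)^{1/6}B(g)^{1/3}$. Hence $\|u-h\|_6\lesssim\varepsilon^{1/3}=R^{-2}$. Since $u$ and $h$ are bounded in $H^1$,
$$\|u^3-h^3\|+\|u^4-h^4\|_1\lesssim R^{-2}. \tag{11}$$

Let $\chi=(1+r^2/R^2)^{-3/4}$. The eigenvalues of $\nabla^2\phi_1$ are $\chi^2$ and $\chi^{2/3}\ge\chi^2$. Also
$$\int\chi^2|\nabla_yh|^2=B(\chi h)+\int\chi(\Delta\chi)h^2.$$
Therefore $\mathcal D(h)\ge B(\chi h)-CR^{-2}$.

Use (2), (5) and (11), together with $\|\Lambda h\|\lesssim R$ and $1-\chi^4\lesssim\theta^2$. We obtain
$$I_\varepsilon'\ge B(\chi h)-\frac\mu2U(\chi h)-C\int\theta^2u^4-\frac CR.$$

The first two terms together are at least $cU(\chi h)$. This is clear if $\mu=-1$. If $\mu=1$, note that multiplication by $\chi$ and the projection $1-\Pi_\varepsilon$ are $L^2$ contractions commuting with $\partial_x$. Thus $\kappa(\chi h)\le\kappa(u)\le\sqrt{\mathcal E}<1$, and (9) applies.

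Replacing $U(\chi h)$ by $U(u)$ costs errors of the same form. Integration in time gives
$$\int_0^TU(u)\,dt\lesssim R^7+\frac TR+\int_0^T\!\!\int\theta^2u^4. \tag{12}$$
So far no symmetry has been used. By Lemma 5, the last term is $O(T/R)$. Take $R=T^{1/8}$. ∎

## 5. Linear estimates and local theory in $\mathbb R^3$

We need a norm that controls scattering and can be made small using Proposition 7. No symmetry is assumed in this section.

Let $P_N$, $N\in2^{\mathbb Z}$, be the usual smooth radial Littlewood–Paley projections onto $N/2\le|(\xi,\eta)|\le2N$. Write
$$\|u\|_{p,q}=\|u\|_{L^p_xL^q_{t,y}}.$$
The symbol of $S(t)$ is $e^{it\omega}$, where $\omega=\xi(\xi^2+|\eta|^2)$. Estimates of type (13) and (14) below are due to Linares–Saut [LS] and Ribaud–Vento [RV], respectively.

**Lemma 8.** *For $g\in L^1\cap L^2$ and $g\in L^2$, respectively,*
$$\|\partial_xS(t)g\|_\infty\lesssim|t|^{-4/3}\|g\|_1, \tag{13}$$
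$$\|P_NS(t)g\|_{\infty,2}\lesssim N^{-1}\|g\|. \tag{14}$$
*For $2<p,q<\infty$ and $\gamma=\frac32-\frac1p-\frac5q$,*
$$\|P_NS(t)g\|_{p,q}\lesssim N^{\gamma}\|g\|\qquad\text{if }\ \tfrac1p+\tfrac1q<\tfrac12, \tag{15}$$
$$\|\partial_xP_NS(t)g\|_{p,q}\lesssim N^{\gamma+1}\|g\|\qquad\text{if }\ \tfrac3{4p}+\tfrac1q<\tfrac12. \tag{16}$$

*Proof.* Restrict to $a<|\xi|<b$ and evaluate the Gaussian integral in $\eta$. The kernel of $\partial_xS(t)$ becomes
$$\frac ct\int_{a<|\xi|<b}\exp\Big(i\Big(t\xi^3+x\xi-\frac{|y|^2}{4t\xi}\Big)\Big)\,d\xi.$$
The third derivative of the phase is $6t+3|y|^2/(2t\xi^4)$, of modulus at least $6|t|$. Van der Corput's lemma bounds the kernel by $C|t|^{-4/3}$, uniformly in $a,b$. Letting $a\to0$ and $b\to\infty$ proves (13).

For the other estimates, scale to $N=1$. The change of variable $\xi\mapsto\tau=\omega$ has Jacobian $3\xi^2+|\eta|^2\sim1$, the symbol of the internal dissipation. Plancherel's theorem in $(t,y)$ gives (14).

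For (15) and (16) we use $TT^*$. Let $\psi$ be the symbol of $P_1$. Up to a constant, the relevant convolution kernels are
$$K_j(t,x,y)=\int\xi^{2j}\psi^2e^{i(t\omega+x\xi+y\cdot\eta)}\,d\xi\,d\eta,\qquad j=0,1.$$
They satisfy $|K_j|\lesssim\langle t\rangle^{-a_j}$, with any $0<a_0<1$ and with $a_1=4/3$. For $j=0$ this holds because the $\eta$-integral is $O(\min(1,|t\xi|^{-1}))$. For $j=1$ it follows from (13).

If $|x|\ge C\langle t\rangle$, integration by parts in $\xi$ gives rapid decay in $x$. Hence $\sup_{t,y}|K_j|\lesssim\langle x\rangle^{-a_j}$.

For fixed $x$, the same change of variable shows that convolution with $K_j$ in $(t,y)$ is bounded on $L^2$, uniformly in $x$. By interpolation, its $L^{q'}\to L^q$ norm is $O(\langle x\rangle^{-a_j(1-2/q)})$. Under the stated conditions, with $a_0$ close to $1$, this function belongs to $L^{p/2}_x$. Young's inequality finishes the proof. ∎

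On a time interval $J$, define $\|u\|_Z=\|u\|_{3,15/2}$ and
$$\|u\|_{X_N}=\|u\|_{L^\infty_tL^2}+N\|u\|_{\infty,2}+N^{-1/2}\|u\|_Z+N^{-1}\|u\|_{12/5,60}.$$
Let $X(J)$ consist of the $u\in C(J;H^1)$ for which
$$\|u\|_X^2=\sum_N\langle N\rangle^2\|P_Nu\|_{X_N}^2<\infty.$$
Lemma 8 gives $\|S(t)P_Ng\|_{X_N}\lesssim\|P_Ng\|$, so $\|S(t)g\|_X\lesssim\|g\|_{H^1}$.

By definition and by Hölder's inequality, respectively,
$$\|P_Nu\|_Z\le\frac{N^{1/2}}{\langle N\rangle}\|u\|_X,\qquad
\|P_Nu\|_Z\le\|P_Nu\|_{12/5,60}^{1/2}\|P_Nu\|_{4,4}^{1/2}\lesssim\|u\|_X^{1/2}\|u\|_{4,4}^{1/2}. \tag{17}$$
Summing the first bound, or the geometric mean of the two, gives
$$\|u\|_Z\lesssim\|u\|_X,\qquad
\|u\|_Z\lesssim\|u\|_X^{3/4}\|u\|_{4,4}^{1/4}\lesssim|J|^{1/16}\|u\|_X. \tag{18}$$

**Lemma 9.** *Let $J=[t_0,t_1]$ and $\Gamma F(t)=\int_{t_0}^tS(t-s)\partial_xF(s)\,ds$. Uniformly in $J$,*
$$\|\Gamma(u_1u_2u_3)\|_X\lesssim\sum_{i=1}^3\|u_i\|_X\prod_{j\ne i}\|u_j\|_Z. \tag{19}$$

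*Proof.* Put $\|F\|_Y=\|F\|_{3/2,30/23}$. The dual of (16) with $(p,q)=(3,30/7)$, for which $\gamma=0$, is
$$\Big\|\int S(-s)\partial_xP_NF(s)\,ds\Big\|\lesssim N\|F\|_Y.$$
We deduce
$$\|P_N\Gamma F\|_{X_N}\lesssim N\|F\|_Y \tag{20}$$
by the Christ–Kiselev argument [ChK].

Normalize $\|F\|_Y=1/2$. Since $3/2\ge30/23$, the quantity $\|F\mathbf 1_{J'}\|_Y^{3/2}$ is superadditive in the time interval $J'$. The function $\lambda(t)=\|F\mathbf 1_{[t_0,t]}\|_Y^{3/2}$ is continuous and nondecreasing. Thus the intervals $J_{j,k}=\lambda^{-1}([k2^{-j},(k+1)2^{-j}))$ satisfy $\|F\mathbf 1_{J_{j,k}}\|_Y\le2^{-2j/3}$.

Up to a set that does not contribute to the integral, $\{s<t\}$ is the disjoint union of the rectangles $J_{j,k}\times J_{j,k+1}$, with $j\ge1$ and $k$ even. For fixed $j$, the corresponding outputs have disjoint time supports. All exponents in $X_N$ are at least $2$, so the norm of their sum is controlled by the $\ell^2$ sum of their norms. Level $j$ therefore contributes $O(N2^{j/2}2^{-2j/3})$. Summing proves (20).

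Next, $P_N$ annihilates $\prod_iP_{\le N/16}u_i$. Subtract this product from $u_1u_2u_3$ and telescope. Hölder's inequality gives $\|fgh\|_Y\le\|f\|_{\infty,2}\|g\|_Z\|h\|_Z$, and $P_{\le N/16}$ is uniformly bounded on $Z$. Hence
$$\|P_N\Gamma(u_1u_2u_3)\|_{X_N}\lesssim\sum_i\Big(\prod_{j\ne i}\|u_j\|_Z\Big)\sum_{N'>N/16}\frac N{N'}\|P_{N'}u_i\|_{X_{N'}}.$$
Multiply by $\langle N\rangle\lesssim\langle N'\rangle$ and apply Young's inequality for sequences. ∎

By (18) and (19), contraction in $X$ solves (1) for a time depending only on $\|u_0\|_{H^1}$, with uniqueness and Lipschitz dependence. The proof of (19) also works with $\langle N\rangle^s$, $s\ge1$, in place of $\langle N\rangle$, so higher regularity persists. These solutions are therefore limits of smooth ones, conserve $M$ and $E$, and agree with those of [G].

If $\sup_t\|u(t)\|_{H^1}\le L$, subdivision of the time interval gives
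$$\|u\|_{X(J)}\le C(L,\ell)\qquad\text{whenever }|J|\le\ell. \tag{21}$$

## 6. Proof of Theorem 1

Let $L=\sup_t\|u(t)\|_{H^1}<\infty$.

**Step 1. For every $\delta>0$ there is $T$ such that**
$$\|S(t-T)u(T)\|_{Z([T,\infty))}\le\delta. \tag{22}$$

For $T>\ell>0$, write $S(t-T)u(T)=S(t)u_0+w_1+w_2$, where
$$w_1=-\mu\int_0^{T-\ell}S(t-s)\partial_x(u^3)\,ds,\qquad
w_2=-\mu\int_{T-\ell}^TS(t-s)\partial_x(u^3)\,ds.$$

The function $w_1=S(t-T+\ell)u(T-\ell)-S(t)u_0$ is a free solution of $H^1$ norm at most $2L$. By (17),
$$\|P_Nw_1\|_Z\lesssim N^{1/2}\langle N\rangle^{-1}L.$$
Since $\|u^3\|_1\lesssim L^3$, estimate (13) gives $\|w_1(t)\|_\infty\lesssim L^3\ell^{-1/3}$ for $t\ge T$.

For $\lambda=29/30$, the pair $(3\lambda,15\lambda/2)$ is admissible in (15). Hence, on $[T,\infty)$,
$$\|P_Nw_1\|_Z\le\|P_Nw_1\|_{3\lambda,15\lambda/2}^{\lambda}\|P_Nw_1\|_{L^\infty}^{1-\lambda}\le C(N,L)\,\ell^{-1/90}.$$
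By dominated convergence in $N$, $\|w_1\|_{Z([T,\infty))}\to0$ as $\ell\to\infty$, uniformly in $T$. Fix $\ell$ so that this norm is at most $\delta/3$.

Let $J=[T-\ell,T]$. By (18), (19) and (21),
$$\|w_2\|_{Z([T,\infty))}\lesssim\|w_2(T)\|_{H^1}\lesssim\|u\|_{X(J)}\|u\|_{Z(J)}^2\le C(L,\ell)\Big(\int_JU\,dt\Big)^{1/8}.$$
By Proposition 7, the right side tends to zero along a sequence $T\to\infty$. Also $\|S(t)u_0\|_{Z([T,\infty))}\to0$ by dominated convergence. This proves (22).

**Step 2. Conclusion.** On $[T,T']$, estimates (19) and (22) give
$$\|u\|_X\le CL+C\|u\|_Z^2\|u\|_X,\qquad\|u\|_Z\le\delta+C\|u\|_Z^2\|u\|_X.$$
The $Z$ norm is continuous in $T'$ and vanishes at $T'=T$. If $\delta$ is small in terms of $L$, a continuity argument gives $\|u\|_Z\le2\delta$ and $\|u\|_X\le2CL$ for all $T'$.

For $t_2>t_1\ge T$, it follows that
$$\|S(-t_2)u(t_2)-S(-t_1)u(t_1)\|_{H^1}\lesssim L\|u\|_{Z([t_1,\infty))}^2.$$
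The right side tends to zero as $t_1\to\infty$. Thus $u$ scatters. ∎

**Remark.** This proof uses only that $T^{-1}\int_0^TU\,dt\to0$. By (12), Theorem 1 therefore holds forward in time without symmetry, provided that
$$\lim_{\rho\to\infty}\limsup_{T\to\infty}\frac1T\int_0^T\!\!\int_{|y|>\rho}u^4=0.$$
Indeed, $\int\theta^2u^4\le(\rho/R)^2U+\int_{|y|>\rho}u^4$, and we let $T$, $R$ and $\rho$ tend to infinity in that order.

## 7. Proof of Theorem 2

Use (8) with $\phi=\phi_2$, and put $D=\|\theta u_r\|^2$. Then
$$I_\varepsilon'=\mathcal D(h)-\langle\Lambda u,u^3\rangle+\langle\Lambda u,\Pi_\varepsilon(u^3)\rangle.$$
By (6) and Plancherel's theorem in $x$, $\mathcal D(h)\le B-D+CR^{-2}M$. Using (2), (5) and Lemmas 5 and 6, we get
$$I_\varepsilon'\le-\delta A-D+CR^{-1}M\sqrt{AD}+CR^{-2}M+\|\Lambda u\|\|\Pi_\varepsilon(u^3)\|.$$
Since $A>m^2/M$, we can fix $R$ so large that the first four terms sum to at most $-\frac\delta2(A+D)$. From now on constants may depend on $R$ and $u_0$.

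By (5), $\|\Lambda u\|\lesssim(A+D)^{1/2}$. The planar inequality $\|g\|_{L^6_y}^3\lesssim\|g\|_{L^2_y}\|\nabla_yg\|_{L^2_y}^2$, Bernstein's inequality in $x$, and (7) give
$$\|\Pi_\varepsilon(u^3)\|\lesssim\varepsilon^{1/2}\|u^3\|_{L^1_xL^2_y}\lesssim\varepsilon^{1/2}(MA)^{1/4}B\lesssim\varepsilon^{1/2}A^{1/2}B.$$
Therefore
$$I_\varepsilon'\le-\big(\tfrac\delta2-C\varepsilon^{1/2}B\big)(A+D),\qquad 1+\varepsilon^2I_\varepsilon^2\lesssim A+D.$$

Suppose $u$ exists on $[0,T]$, and let $B_T=\sup_{[0,T]}B$. Choose $\varepsilon=c_0B_T^{-2}$ with $c_0$ small and independent of $T$. On $[0,T]$ we obtain $I_\varepsilon'\le-c(1+\varepsilon^2I_\varepsilon^2)$, that is,
$$\frac d{dt}\arctan(\varepsilon I_\varepsilon)\le-c\varepsilon.$$
Hence $c\varepsilon T\le\pi$, so $B_T^2\gtrsim T$. This is the asserted bound. ∎

## 8. Proof of Theorem 3

Now $n=3$. Suppose that $u\in C([0,\infty);H^s)$. Put
$$G(t)=\|\nabla u(t)\|^2,\qquad F(T)=\int_0^TG\,dt,\qquad \mathcal F(T)=\int_0^TF\,dt.$$
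Constants may depend on $u_0$, and on the parameters $R,\beta$ below once they are fixed.

**Step 1. The sign of the transverse virial.** Let $\sigma=\|\nabla W\|^2=4E(W)$. The sharp Sobolev inequality of Aubin and Talenti [Ta] is
$$U(g)\le\sigma^{-1}\|\nabla g\|^4.$$
It gives $E\ge G/2-G^2/(4\sigma)$, so $G\ne\sigma$. By continuity, $G>\sigma$ at all times. In particular, $U=2G-4E\lesssim G$.

Put $b=B/3$. Apply the Sobolev inequality to $u(t,\lambda x,y)$ with $\lambda^2=b/A$. This gives
$$U\le16b\sqrt{Ab}/\sigma\le8b(A+b)/\sigma,$$
and consequently
$$0>E-\frac\sigma4\ge\Big(b-\frac\sigma4\Big)\Big(1-\frac{2(A+b)}\sigma\Big).$$
If $A+b\le\sigma/2$, then $2b=G-(A+b)>\sigma/2$, and the right side is nonnegative. Hence $A+b>\sigma/2$.

Choose $\delta\in(0,1)$ with $E\le(1-\delta)\sigma/4$. Then
$$B-\tfrac34U=3E-\tfrac32(A+b)\le-\tfrac32\delta(A+b)\le-\tfrac\delta2G. \tag{23}$$

**Step 2. A variance inequality.** For $\beta>0$ define
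$$\zeta=S(t)\Pi_\beta u_0,\qquad
v=S(t)\partial_x^{-1}(1-\Pi_\beta)u_0-\int_0^tS(t-t')u^3(t')\,dt'.$$
Then $v\in C_tH^s$ is axisymmetric, $h:=v_x=u-\zeta$, and $v_t+\Delta h+u^3=0$.

Apply Lemma 4 with $\phi=\phi_2$. By (2), (5), (6) and Lemma 5,
$$I'\le B(u-\zeta)-\tfrac34U+CR^{-2}M(1+G)+\|\Lambda\zeta\|_4U^{3/4}.$$
We have $\|\Lambda\zeta\|_4\lesssim R\|\zeta\|_{H^2}$. Also $\|\zeta(t)\|_{H^2}=\|\Pi_\beta u_0\|_{H^2}$, which tends to zero as $\beta\to0$.

Recall that $G>\sigma$ and $U\lesssim G$. Fix first $R$ large and then $\beta$ small. Then (23) gives $I'\le-cG$.

Integrate (4), using $\phi\ge0$ and $\|u^3\|_1\le(MU)^{1/2}\lesssim G^{1/2}$. For $T\ge1$,
$$\mathcal F(T)\lesssim T+F(T)^{1/2}\,\|\phi v\|_{L^2(0,T;L^\infty)}. \tag{24}$$
It remains to bound the last norm with a power of $F$ smaller than $1/2$.

**Step 3. A planar equation for $w=\phi v$.** Regard axisymmetric functions as functions of $(x,r)\in\mathbb R^2$ that are even in $r$. Since $\Delta_y=\partial_r^2+\frac2r\partial_r$,
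$$w_t+\partial_x(\partial_x^2+\partial_r^2)w=k-\phi u^3,\qquad
k=2\Big(\phi'-\frac\phi r\Big)h_r+\phi''h. \tag{25}$$

We have $\phi\lesssim\min(r^2,1)\le|r|$ and $|k|\lesssim|rh_r|+|h|$. Lebesgue measure on $\mathbb R^4$ corresponds to a multiple of $r^2\,dx\,dr$. Hardy's inequality $\int h^2\,dr\le4\int r^2h_r^2\,dr$ therefore gives
$$\|w(0)\|_{L^2(\mathbb R^2)}\lesssim1,\qquad
\|k\|_{L^2(\mathbb R^2)}+\|\phi u^3\|_{L^1(\mathbb R^2)}\lesssim G^{1/2}. \tag{26}$$

Duhamel's formula for (25) holds in $L^2(\mathbb R^2)$, with no extra term on the axis. To see this, mollify $v$ and $u^3$ with a radial kernel on $\mathbb R^4$. The resulting functions are smooth and even in $r$, and satisfy (25) pointwise. By the weight bounds and Hardy's inequality, the approximations of $w$, $k$ and $\phi u^3$ converge in $C([0,T];L^2(\mathbb R^2))$.

**Step 4. Estimate of $w$.** Let $S_2(t)$ be the linear group of (25), and let $0<\varepsilon\le1\le T$. Evaluate the Gaussian integral in the variable dual to $r$. The kernel of $\Pi_\varepsilon S_2(t)$ is then bounded by
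$$C\int_{|\xi|\le\varepsilon}|t\xi|^{-1/2}\,d\xi\lesssim(\varepsilon/|t|)^{1/2}.$$
On $[0,T]$, Young's inequality in time and $TT^*$ give, respectively,
$$\Big\|\int_0^t\Pi_\varepsilon S_2(t-t')f(t')\,dt'\Big\|_{L^2_tL^\infty}\lesssim(\varepsilon T)^{1/2}\|f\|_{L^2_tL^1},$$
$$\|\Pi_\varepsilon S_2(t)g\|_{L^2_tL^\infty}\lesssim(\varepsilon T)^{1/4}\|g\|_{L^2}.$$

Apply the first estimate to $\phi u^3$. Apply the second to $w(0)$ and, by Minkowski's inequality, to $k$. With $F=F(T)\ge\sigma T$, the bounds (26) yield
$$\|\Pi_\varepsilon w\|_{L^2_tL^\infty}\lesssim(\varepsilon T)^{1/2}F^{1/2}+(\varepsilon T)^{1/4}\big(1+(TF)^{1/2}\big)\lesssim\varepsilon^{1/4}T^{3/4}F^{1/2}.$$

For the remaining frequencies use $w_x=\phi h$. For $r>0$,
$$r^2\|h(\cdot,r)\|_{L^2_x}^2\le2\int_{\mathbb R}\int_r^\infty\rho^2|hh_\rho|\,d\rho\,dx\lesssim\|h\|\|\nabla_yh\|\lesssim G^{1/2}.$$
Cauchy–Schwarz in $\xi$ gives $\|(1-\Pi_\varepsilon)w(t)\|_\infty\lesssim\varepsilon^{-1/2}G^{1/4}$. Hence
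$$\|(1-\Pi_\varepsilon)w\|_{L^2_tL^\infty}\lesssim\varepsilon^{-1/2}T^{1/4}F^{1/4}.$$

For large $T$, choose $\varepsilon=T^{-2/3}F^{-1/3}\le1$. The two bounds combine to give
$$\|w\|_{L^2(0,T;L^\infty)}\lesssim T^{7/12}F^{5/12}. \tag{27}$$

**Step 5. Conclusion.** By (24), (27) and $F\ge\sigma T$, for all large $T$,
$$\mathcal F(T)\lesssim T^{7/12}F(T)^{11/12}.$$
Since $\mathcal F'=F$, this implies
$$\frac d{dT}\mathcal F^{-1/11}\le-cT^{-7/11}.$$
The integral of $T^{-7/11}$ diverges at infinity, whereas $\mathcal F^{-1/11}$ is positive. This contradiction shows that the lifespan is finite. ∎
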